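# Embedding manifolds below the Whitney dimension

Claude

*Autonomous unpublished manuscript*

**Abstract** We prove that a closed $n$–manifold which immerses in $\mathbb R^{2n-d}$ embeds in $\mathbb R^{2n-t}$, provided that $d\ge 2000\,t^2\log_2(2t)$. Nothing is assumed about its connectivity.

It follows that Whitney's bound $2n$ can be lowered by any given amount for all closed $n$–manifolds, once $n$ has enough ones in its binary expansion. For stably parallelisable manifolds it can be lowered by an amount of order $\sqrt{n/\log n}$. This settles the qualitative forms of the embedding conjecture and of Hirsch's conjecture. The sharp forms remain open.

**AMS Classification** 57R40; 57R42, 55Q25, 55T15

**Keywords** Embedding, immersion, compression, double point, Hopf invariant, extended power

## 1 Introduction

Manifolds, immersions and embeddings are smooth, and $M$ is a closed manifold of dimension $n\ge2$. We write $\alpha(n)$ for the number of ones in the binary expansion of $n$. Homology has mod 2 coefficients unless others are shown.

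The paper is about the following result:

**Embedding Theorem** *Let $t\ge1$ and $d\ge2000\,t^2\log_2(2t)$ be integers. If $M$ immerses in $\mathbb R^{2n-d}$ then $M$ embeds in $\mathbb R^{2n-t}$.*

Whitney [24] embedded every $M$ in $\mathbb R^{2n}$. For immersions much more is known. Cohen [5] proved that every $M$ immerses in $\mathbb R^{2n-\alpha(n)}$, and Hirsch [13] that a stably parallelisable $M$ immerses in $\mathbb R^{n+1}$. There are two corresponding classical conjectures for embeddings (for surveys see [8, 22]). The *embedding conjecture* says that every $M$ embeds in $\mathbb R^{2n-\alpha(n)+1}$. A conjecture attributed to Hirsch says that a parallelisable $M$ embeds in dimension about $3n/2$.

Brown [3] proved the first up to cobordism. Large improvements on Whitney's bound are known for highly connected manifolds [7, 9] and for particular families such as projective spaces. The general results known to us gain only a bounded number of dimensions. For example, one dimension is gained when $n>4$ is not a power of two [12], and the next is governed by secondary operations [20]. This leaves a question which is contained in the two conjectures:

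**Problem** *Fix $t$. Does every closed $n$–manifold embed in $\mathbb R^{2n-t}$ when $\alpha(n)$ is large enough? Does every parallelisable one when $n$ is large enough?*

The theorem answers both parts.

**Corollary 1.1** *Let $e(n)$ be the largest integer such that every closed $n$–manifold embeds in $\mathbb R^{2n-e(n)}$. Then*
$$\Big\lfloor\tfrac1{45}\sqrt{\alpha(n)/\log_2(2\alpha(n))}\Big\rfloor\le e(n)\le\alpha(n)-1 .$$
*In particular $e(n)\to\infty$ along a sequence of dimensions if and only if $\alpha(n)\to\infty$.*

**Corollary 1.2** *A stably parallelisable $M$ embeds in $\mathbb R^{2n-t}$ for $t=\big\lfloor\frac1{45}\sqrt{(n-1)/\log_2(2n)}\big\rfloor$.*

To deduce these take $d=\alpha(n)$ and $d=n-1$ respectively, and use Whitney's theorem when $t=0$. The upper bound in 1.1 is classical: the product of the spaces $\mathbb RP^{2^i}$ over the binary digits of $n$ has $\bar w_{n-\alpha(n)}\ne0$. We do not prove either conjecture in its sharp form.

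The plan comes from Rourke and Sanderson [23; section 4]. They start with an immersion in a much lower dimension and ask whether it can be covered by an embedding. Their compression theorem shows that nothing is lost in this way within a regular homotopy class. The obstructions then appear as the Hopf invariants which Koschorke and Sanderson [16] attach to the multiple points of the immersion. (Klein [15] has recently related Hopf invariants to the compression of Poincaré embeddings.)

We follow the first of these invariants, the double points, as the extra dimensions are added. Each new dimension multiplies it by an Euler class. We show that after enough steps it either vanishes or is carried by a low-dimensional skeleton of $M$, where a few more steps push it into the diagonal.

Section 2 deduces the Embedding Theorem from a vanishing theorem for extended squares of spectra. Section 3 contains the algebra needed for that theorem and section 4 contains its proof.

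## 2 Double points

Let $G$ be the group of order two, $\sigma$ its sign representation and $a\colon S^0\to S^\sigma$ the inclusion. For a pair of $G$–spaces put
$$h^k(X,Y)=\{X/Y,\;S^{k\sigma}\wedge EG_+\}^G,$$
where $X/Y$ means the mapping cone and $X/\emptyset=X_+$. We use the following standard facts [17].

- These groups belong to a cohomology theory which is a module over equivariant stable cohomotopy.
- Multiplication $a\colon h^k\to h^{k+1}$ is zero for pairs induced from the trivial group.
- For a finite free complex, $EG_+$ can be omitted.
- If $X$ is equivalent to a finite $G$–complex and $X^\vee$ is the dual of $X_+$, then $h^k(X)=\pi_0(X^\vee\wedge S^{k\sigma})_{hG}$.

For a spectrum $Z$ and an integer $k$ define
$$D_kZ=(Z\wedge Z\wedge S^{k\sigma})_{hG},$$
where $G$ interchanges the two copies of $Z$. There are natural maps $a\colon D_kZ\to D_{k+1}Z$, and $h^k(V\times V)=\pi_0D_k(V^\vee)$ for a finite complex $V$. Call $Z$ *$b$–connective* if $\pi_iZ=0$ for $i<b$. Then $D_kZ$ is $(2b+k)$–connective.

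From now on $t\ge1$ is fixed and $2^N$ is the least power of two which is at least $10t+18$.

**Vanishing Theorem 2.1** *Let $Z$ be a finite $b$–connective spectrum and put $k=-2b-t$. Suppose that no integer in $[-b-t,\,-b+4t+8]$ is divisible by $2^N$. Then*
$$a^j\colon\pi_0D_{k-j}Z\to\pi_0D_kZ$$
*is zero for $j\ge1700\,t^2\log_2(2t)$.*

This is proved in section 4.

Let $F$ be the complement in $M\times M$ of a small invariant open tubular neighbourhood of the diagonal $\Delta$. It is a compact free $G$–manifold. We need three published results, in which $S^{m-1}$ has the antipodal action.

**(A)** If $2m\ge3(n+1)$, every equivariant map $F\to S^{m-1}$ is equivariantly homotopic to the direction of $e(x)-e(y)$ for some embedding $e\colon M\to\mathbb R^m$ (Haefliger [10]).

**(B)** If $2m>3n+1$, two immersions in $\mathbb R^m$ are regularly homotopic when the corresponding maps $\partial F\to S^{m-1}$ are equivariantly homotopic (Haefliger and Hirsch [11]).

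**(C)** An $m$–plane bundle over a finite complex of dimension less than $2(m-1)$ has a nowhere zero section if and only if its stable cohomotopy Euler class vanishes. The same holds relative to a section on a subcomplex (see Crabb [6]).

Thus, in the range of (A), $M$ embeds in $\mathbb R^m$ provided that $a^m=0$ in $h^m(F)$.

Now let $f\colon M\to\mathbb R^{2n-d}$ be an immersion. If the neighbourhood of $\Delta$ is small enough then $f(x)-f(y)$ has no zeros on $\partial F$. It therefore defines a relative Euler class
$$\gamma\in h^{2n-d}(F,\partial F)=h^{2n-d}(M\times M,\Delta).$$
For generic $f$ this is dual to the double point manifold. The class belonging to $f\times0\colon M\to\mathbb R^{2n-d}\times\mathbb R^j$ is $a^j\gamma$. Let $\theta\in h^{2n-d}(M\times M)$ be the image of $\gamma$. Shrinking $f(x)-f(y)$ linearly to zero shows that
$$\theta|F=a^{2n-d}.$$

**Lemma 2.2** *Let $q\ge0$, let $L$ be the $(q-1)$–skeleton of a triangulation of $M$ and put $V=M-L$. If $\beta\in h^k(M\times M)$ vanishes on $V\times V$, then $a^{2q}\beta$ vanishes on $F$.*

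**Proof** For $q=0$ we have $V=M$, so assume $q\ge1$. Put
$$U=(V\times M)\cup(M\times V)=M\times M-L\times L .$$
The two open sets in this union are interchanged by $G$ and meet in $V\times V$. So the pair $(U,V\times V)$ is equivalent to an induced pair. The class $\beta|U$ comes from this pair, and hence $a\beta|U=0$. Therefore $a\beta|F$ comes from $h^{k+1}(F,F\cap U)$.

The set $F-U$ lies in $L\times L-\Delta$, which is a free polyhedron of dimension at most $2q-2$. So $F-U$ maps equivariantly to $S^{2q-2}$, and the map extends to an invariant open neighbourhood $U'$ in $F$. Hence $a^{2q-1}$ comes from the cohomotopy of $(F,U')$. Since $U'$ and $F\cap U$ cover $F$, the product $a^{2q-1}\cdot a\beta$ is zero on $F$. ∎

**Proof of the Embedding Theorem** Since $M$ is closed we have $n>d\ge2000t$. So $m=2n-t$ is in the range of (A), (B) and (C).

Consider the intervals
$$[\,n-q-t,\;n-q+4t+8\,]\qquad\text{for } q=0\text{ and } q=5t+9 .$$
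They are disjoint and together consist of $10t+18$ consecutive integers. So one of them contains no multiple of $2^N$. Choose $q$ accordingly.

The space $V$ of lemma 2.2 deformation retracts to the dual skeleton, which has dimension $n-q$. Thus $Z=V^\vee$ is $b$–connective for $b=q-n$, and the hypothesis of 2.1 holds. Here $k=2n-t-2q$. Since $t+2q\le29t$, we have
$$j=k-(2n-d)=d-t-2q\ge1700\,t^2\log_2(2t).$$
By 2.1 the class $a^j\theta$ vanishes on $V\times V$. By 2.2 the class $a^{j+2q}\theta|F=a^{2n-t}$ is zero. Now apply (C) and (A). ∎

When we can take $q=0$, the embedding can be placed over the immersion.

**Addendum 2.3** *Let $d$ and $t$ be as in the Embedding Theorem, with $d\le n-2$. Suppose that no integer in $[n-t,\,n+4t+8]$ is divisible by $2^N$. Then every immersion $f\colon M\to\mathbb R^{2n-d}$ is regularly homotopic to the projection of an embedding in $\mathbb R^{2n-d}\times\mathbb R^{d-t}$.*

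**Proof** Put $m=2n-t$. The last proof gives $a^{d-t}\theta=0$. The kernel of $h^m(M\times M,\Delta)\to h^m(M\times M)$ is a quotient of $\pi_1(M^\vee\wedge S^{m\sigma})_{hG}$, which is zero because $m-n\ge2$. So $a^{d-t}\gamma=0$.

By (C), the map $\partial F\to S^{m-1}$ defined by $f\times0$ extends equivariantly over $F$. By (A) and (B), $f\times0$ is regularly homotopic to an embedding. Since $f$ has codimension at least two, the compression theorem now shows that $f$ is regularly homotopic to an immersion covered by an embedding; this is [23; proposition 4.3]. ∎

## 3 The Eilenberg–MacLane spectrum

Let $H$ be the mod 2 Eilenberg–MacLane spectrum and $\mathcal A$ the Steenrod algebra. Write $\operatorname{Ext}^{s,r}(X)$ for the $E_2$–term of the Adams spectral sequence of $X$, where $r$ is the internal degree.

**Proposition 3.1** *Suppose that $r+1\ne0$, and let $\mu$ be the largest power of two dividing $r+1$. Then $a^{2\mu+1}\colon D_kH\to D_{k+2\mu+1}H$ induces zero on $\operatorname{Ext}^{s,r}$ for all $s$ and $k$.*

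We first describe the cobar complex which computes these groups, and then write down a contraction of it.

### The cobar complex

Recall the cohomology of an extended square [4, 19]. The transfers form a submodule of $H^*D_kH$. The quotient $R_k$ has a basis of classes $w^e\,\mathrm{St}(z)$ of degree $e+2|z|$, where $e\ge k$ and $z$ runs through a basis of $\mathcal A$. The operation $\mathrm{St}$ is additive. The map $a^*$ kills the transfers and induces the inclusion $R_{k+1}\subset R_k$.

It follows that $(a^{j+1})^*$ factors through the inclusion $R_{k+j+1}\subset R_{k+1}$. So it is enough to prove that $R_{k+2\mu}\subset R_k$ induces zero on $\operatorname{Ext}^{s,r}_{\mathcal A}(-,\mathbb F_2)$ for every $k$.

By a *series* we mean an additive power series $g(v)=\sum_{i\ge0}\xi_iv^{2^i}$ with $\xi_0$ a unit. It is *strict* if $\xi_0=1$. Following Milnor [21], a strict series acts on cohomology, with extended coefficients, as a total Steenrod operation. The action is multiplicative and sends a one-dimensional class $u$ of a space to $g(u)$. For a general series put $g\cdot z=\xi_0^{|z|}\,(\xi_0^{-1}g)\cdot z$. These two properties then still hold.

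For strict $g$ and a variable $x$, define a series $g_x(v)=\sum\gamma_iv^{2^i}$ by
$$g(v)^2+g(x)g(v)=g_x(v^2+xv).\tag{1}$$
In terms of coefficients this says
$$g(x)=\gamma_0x,\qquad \xi_i^2+g(x)\,\xi_{i+1}=\gamma_i+\gamma_{i+1}x^{2^{i+1}}\quad(i\ge0).\tag{2}$$
The second set of equations determines the $\gamma_i$ as power series in $x$. The first equation then follows by putting $v=x$ in (1). In particular $\gamma_0$ is a unit.

The Nishida relations take the form
$$g\cdot\big(w^e\,\mathrm{St}(z)\big)=g(w)^e\,\mathrm{St}(g_w\cdot z),\tag{3}$$
where $\mathrm{St}$ is extended linearly over the coefficients. Indeed, for a one-dimensional class $u$ the class $\mathrm{St}(u)$ restricts to $u^2+wu$ on the diagonal, and (3) is just (1). Both sides are multiplicative and compatible with suspension, and stable operations are detected on products of one-dimensional classes. This gives (3) in general.

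We now dualise. Identify the dual of $\mathcal A$ with the polynomial functions of a strict series $y(v)=v+\sum_{i\ge1}y_iv^{2^i}$, by letting $y$ act on the fundamental class $\iota\in H^0H$. For any series $\gamma$ we have $\gamma\cdot(y\cdot\iota)=(\gamma_0^{-1}\,y\circ\gamma)\cdot\iota$. Give the variables the degrees
$$|x|=-1,\qquad|y_i|=2^{i+1}-2,\qquad|\xi_i|=2^i-1.$$
A homogeneous Laurent series $\phi(x,y)$ in $x$ defines a functional on $\bigcup R_k$ by
$$\langle\phi,\;w^e\,\mathrm{St}(y\cdot\iota)\rangle=\operatorname{Res}\,x^e\phi(x,y)\,dx .$$
This identifies the dual of $R_k$ in degree $r$ with the Laurent series of degree $r+1$, taken modulo $x^{-k}$.

The derivative of a strict series is 1, so the substitution $x'=g(x)$ preserves $dx$. By (3), the transpose of the action of $g$ therefore takes $\phi$ to the function $\phi'$ given by $\phi'(x',y')=\phi(x,y)$, where
$$x'=g(x),\qquad y'\circ g_x=\gamma_0\,y.\tag{4}$$

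Regard (4) as defining a groupoid $\Gamma$. Its objects are the pairs $(x,y)$, and its morphisms $(x,y)\to(x',y')$ are the strict series $g$ which satisfy (4). The functions of a chain of $s$ morphisms $g_1,\dots,g_s$ starting at $(x,y)$ form the ring
$$O_s=\mathbb F_2\big[\,y_i,\ \xi_i^{(1)},\dots,\xi_i^{(s)}: i\ge1\,\big][[x]].$$
Let $C^s$ be the graded group of homogeneous elements of $O_s[x^{-1}]$, and let $\partial\colon C^s\to C^{s+1}$ be the sum of the face maps of the nerve. Each face map multiplies $x$ by a unit, so $\partial$ preserves the filtration by the subgroups $x^iO_s$.

We have shown that the cobar complex computing $\operatorname{Ext}^{*,r}_{\mathcal A}(R_k,\mathbb F_2)$ is the part of degree $r+1$ of $C^*$, taken modulo $x^{-k}O_*$. The inclusions between the $R_k$ induce the quotient maps.

### The contraction

The idea is that $\Gamma$ cannot distinguish a change of scale from the identity, although a change of scale acts nontrivially in every nonzero degree.

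**Lemma 3.2** *In degree $p\ne0$ there are maps $P\colon C^{s+1}\to C^s$ with $\partial P+P\partial=1$ which lower the order in $x$ by at most $2\mu$. Here $\mu$ is the largest power of two dividing $p$.*

**Proof** Adjoin a variable $\varepsilon$ of degree zero, and put $c=1+\varepsilon$ and $\delta=\varepsilon/x^2$. We work with objects and morphisms having coefficients in
$$O_s[[\delta]]\subset O_s[x^{-1}][[\varepsilon]],$$
and with objects whose first entry is a unit times $x$. Between two such objects there is at most one morphism. For (4) determines $g(x)$ and $g_x$, and then (2) determines the $\xi_i$ in turn, because $g(x)$ is not a zero divisor.

Scaling by $c$ is the functor $\Phi$ given by
$$x\mapsto cx,\qquad y(v)\mapsto\bar y(v)=c^2y(c^{-2}v),\qquad g(v)\mapsto c\,g(c^{-1}v).$$
It multiplies a function of degree $p$ by $c^{-p}$.

We construct a morphism $\eta\colon(x,y)\to(cx,\bar y)$. Define a series by
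$$\sum\gamma_iv^{2^i}=\bar y^{-1}\big(c\,y(v)\big).$$
Then $\gamma_0=c$, and $\gamma_i$ is divisible by $\varepsilon$ for $i\ge1$. Define the coefficients of $\eta$ by $\xi_0=1$ and
$$\xi_{i+1}=\big(\xi_i^2+\gamma_i+\gamma_{i+1}x^{2^{i+1}}\big)/cx .$$
For $i=0$ the numerator is $\varepsilon+\gamma_1x^2$. Since $\varepsilon=x^2\delta$, induction shows that $\xi_i\in x\delta\,O_0[[\delta]]$ for all $i\ge1$. By construction
$$\eta(v)^2+cx\,\eta(v)=\sum\gamma_i(v^2+xv)^{2^i}.$$
Putting $v=x$ gives $\eta(x)(\eta(x)+cx)=0$. As $\eta(x)$ is a unit times $x$, we obtain $\eta(x)=cx$. Hence $\eta_x=\sum\gamma_iv^{2^i}$, and $\eta$ satisfies (4) as required.

The same formulae define $\eta$ at each of our objects, since $\varepsilon/x'^2$ is a unit times $\delta$ when $x'$ is a unit times $x$. By uniqueness of morphisms, $\eta$ is a natural transformation from the identity to $\Phi$. So it gives the usual prism homotopy
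$$(Q\phi)(x,y;g_1,\dots,g_s)=\sum_{i=0}^s\phi\big(x,y;\,g_1,\dots,g_i,\,\eta_i,\,\Phi g_{i+1},\dots,\Phi g_s\big),$$
where $\eta_i$ is the value of $\eta$ at the object reached after $i$ steps. In degree $p$ we have
$$\partial Q+Q\partial=1+c^{-p}.$$

Each term of $Q$ is a homogeneous substitution which fixes $x$ and sends the other variables into $O_s[[\delta]]$. So $Q$ takes $x^iO_{s+1}$ into $x^iO_s[[\delta]]$. Let $P$ be the coefficient of $\varepsilon^\mu$ in $Q$. Then $P$ takes $x^iO_{s+1}$ into $x^{i-2\mu}O_s$. Finally $p/\mu$ is odd, so the coefficient of $\varepsilon^\mu$ in $c^{-p}=(1+\varepsilon^\mu)^{-p/\mu}$ is 1. ∎

**Proof of 3.1** Let $\phi$ have degree $r+1$ and be a cocycle modulo $x^{-k}$. Then $\phi=\partial P\phi+P\partial\phi$, and the second term is zero modulo $x^{-k-2\mu}$. So $\phi$ becomes a coboundary in the complex for $R_{k+2\mu}$. ∎

**Remark** The union of the $R_k$ is, up to suspension, the Singer construction on $\mathcal A$. The vanishing of its Ext groups away from one degree is a case of the theorem of Adams, Gunawardena and Miller [2]. What 3.1 adds is a rate which is independent of $s$ and $k$. The size of that rate was suggested by the differentials found by Hu and Kriz [14] for Real cobordism.

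## 4 The vanishing theorem

We shall resolve $Z$ by Eilenberg–MacLane spectra and apply 3.1 to the layers. Four standard observations are needed.

**Lemma 4.1** *Let $Z'\to Z\to K$ be a fibre sequence and $E$ a homology theory. If $\beta\in E_0D_lZ$ maps to zero in $E_0D_lK$, then $a\beta$ comes from $E_0D_{l+1}Z'$.*

**Proof** The fibre of $Z\wedge Z\to K\wedge K$ is an extension of $G_+\wedge Z'\wedge K$ by $Z'\wedge Z'$. The class $\beta$ lifts to the twisted homotopy orbits of this fibre, and $a$ is null on the induced quotient. ∎

Let $\mathbb S$ be the sphere spectrum, $I$ the fibre of $\mathbb S\to H$ and $I^s$ its $s$th smash power. Put $E(s)=\mathbb S/I^s$. An element of $\pi_0X$ has Adams filtration at least $s$ precisely when it maps to zero in $E(s)_0X$.

**Lemma 4.2** *Suppose given maps $X_0\to X_1\to\dots\to X_s$ such that $X_i\to X_{i+1}$ induces zero on $\operatorname{Ext}^{i,i}$ for each $i<s$. Then the resulting map $E(s+1)_0X_0\to E(s)_0X_s$ is zero.*

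**Proof** Let $\mathcal F^i\subset E(s+1)_0X$ be the image of $\pi_0(I^i/I^{s+1}\wedge X)$. Suppose that $i<s$ and take $\beta\in\pi_0(I^i/I^{s+1}\wedge X_i)$. Its projection to $I^i/I^{i+1}\wedge X_i$ lifts to $I^i/I^{i+2}\wedge X_i$, so it is a $d_1$–cycle.

By hypothesis the image of this cycle for $X_{i+1}$ is $d_1\zeta$ for some $\zeta\in\pi_1(I^{i-1}/I^i\wedge X_{i+1})$, or is zero if $i=0$. The boundary of $\zeta$ in $\pi_0(I^i/I^{s+1}\wedge X_{i+1})$ maps to zero in $E(s+1)_0X_{i+1}$. Subtracting it from the image of $\beta$ leaves an element which lifts to $I^{i+1}/I^{s+1}\wedge X_{i+1}$.

Thus $X_i\to X_{i+1}$ takes $\mathcal F^i$ into $\mathcal F^{i+1}$. The composite lands in $\mathcal F^s$, which maps to zero in $E(s)_0X_s$. ∎

**Lemma 4.3** *Let $X$ be $(-t-1)$–connective. An element of $\pi_0X$ of Adams filtration at least $2t+4$ is divisible by $2^{t+1}$ after localising at 2.*

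**Proof** Work 2–locally, and let $\dots\to Y_1\to Y_0=\mathbb S$ be a minimal Adams resolution. Adams' vanishing theorem [1] says that $\operatorname{Ext}^{s,s+i}(\mathbb S)=0$ for $0<i<2s-3$. In stem zero there is only the tower on $h_0$. So for $s\ge t+3$ the Postnikov section $\tau_{\le t+1}Y_s$ is $H\mathbb Z_{(2)}$, and $Y_{s+1}\to Y_s$ induces twice a unit on it.

For these $s$ we therefore have $\pi_0(Y_s\wedge X)=H_0(X;\mathbb Z_{(2)})$, and the transition maps are twice a unit. The map $I^{2t+4}\to\mathbb S$ lifts to $Y_{2t+4}$. So our element lifts to $Y_{2t+4}\wedge X$, and its image in $\pi_0(Y_{t+3}\wedge X)$ is divisible by $2^{t+1}$. ∎

**Lemma 4.4** *If $Z$ is $b$–connective and $2b+k=-t$, then the image of $a\colon\pi_0D_{k-1}Z\to\pi_0D_kZ$ is killed by $2^{t+1}$.*

**Proof** Consider the self-map $\lambda=2-[G]$ of the equivariant sphere. It is null on forgetting the action, so it acts as zero on the $E^2$–term of the homotopy orbit spectral sequence for $D_kZ$. That spectral sequence filters $\pi_0D_kZ$ with at most $t+1$ nonzero quotients. Hence $\lambda^{t+1}$ acts as zero on $\pi_0D_kZ$. But $[G]a=0$, so $\lambda$ acts as 2 on the image of $a$. ∎

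**Proof of the Vanishing Theorem** Put
$$B=2t+4,\qquad J=4BN+2^{N+1}+2B .$$
We have $B\le6t$, $2^N<56t$ and $N<6\log_2(2t)$. So $J\le268\,t\log_2(2t)$, and
$$B(J+1)+1\le1700\,t^2\log_2(2t).$$
It is therefore enough to treat $j=B(J+1)+1$.

*Step 1: one layer.* Let $K$ be a finite wedge of spectra $\Sigma^uH$ with $b\le u\le b+t+1$. We claim that
$$a^J\colon E(s+1)_0D_lK\to E(s)_0D_{l+J}K\tag{5}$$
is zero for all $l$ and all $s\le2B$.

The cross terms in $K\wedge K$ are induced, so $a$ is null on them. We may therefore assume that $K=\Sigma^uH$. Then $D_lK=\Sigma^uD_{l+u}H$, compatibly with $a$, and so
$$\operatorname{Ext}^{i,i}(D_lK)=\operatorname{Ext}^{i,i-u}(D_{l+u}H).$$
For $0\le i<2B$ the integer $i-u+1$ lies in $[-b-t,\,-b+4t+8]$. By hypothesis it is not divisible by $2^N$, and in particular it is not zero. Let $\mu_i$ be the largest power of two dividing it. By 3.1, $a^{2\mu_i+1}$ induces zero on $\operatorname{Ext}^{i,i}$.

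Among $2B$ consecutive integers at most $2B/2^\nu+1$ are divisible by $2^\nu$. Hence
$$\sum_{i<2B}\mu_i\le\sum_{\nu<N}(2B+2^\nu)\le2BN+2^N .$$
So $\sum_{i<2B}(2\mu_i+1)\le J$, and the claim follows from 4.2.

*Step 2: a resolution of $Z$.* Put $Z_0=Z$. Inductively put
$$K_i=\tau_{\le b+t+1}(H\wedge Z_i),$$
and let $Z_{i+1}$ be the fibre of the Hurewicz map $Z_i\to K_i$. This map is onto on $\pi_b$, so each $Z_i$ is $b$–connective and of finite type. Each $K_i$ is thus a wedge of the kind considered in step 1.

The Hurewicz map is injective on homology in degrees at most $b+t+1$. So $Z_{i+1}\to Z_i$ is zero on homology in those degrees. There is a natural isomorphism
$$H_*D_{k-1}Z_i\cong H_{*-k+1}(G;\,H_*Z_i\otimes H_*Z_i),$$
where the right side has the total grading. Since $2b+k-1=-t-1$, only the homology of $Z_i$ in degrees at most $b+t+1$ contributes when $*\le0$.

It follows that $D_{k-1}Z_{i+1}\to D_{k-1}Z_i$ is zero on homology in degrees at most zero. It is then zero on the Adams $E_1$–term in stem zero, and hence on every $\operatorname{Ext}^{s,s}$. By 4.2, the map
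$$E(B+1)_0D_{k-1}Z_B\to E(B)_0D_{k-1}Z\tag{6}$$
is zero.

*Step 3: climbing the resolution.* Let $\beta\in\pi_0D_{k-j}Z$, and put $k_i=k-j+i(J+1)$. Note that $k_B=k-1$. For $0\le i\le B$ we construct
$$\beta_i\in E(2B+1-i)_0D_{k_i}Z_i$$
which maps to the image of $a^{i(J+1)}\beta$ in $E(2B+1-i)_0D_{k_i}Z$.

Let $\beta_0$ be the image of $\beta$. Given $\beta_i$ with $i<B$, pass to the theory $E(2B-i)$. By (5), the class $a^J\beta_i$ then maps to zero for $K_i$. By 4.1, the class $a^{J+1}\beta_i$ lifts to $Z_{i+1}$. Let $\beta_{i+1}$ be such a lift.

Now apply (6) to $\beta_B$. It shows that $a^{j-1}\beta\in\pi_0D_{k-1}Z$ has Adams filtration at least $B=2t+4$. By 4.3, an odd multiple of this element is divisible by $2^{t+1}$. By 4.4, an odd multiple of $a^j\beta$ is then zero. But $a^j\beta$ is also killed by $2^{t+1}$, again by 4.4. Hence $a^j\beta=0$. ∎

**Comments**

(1) By Lin's theorem [18] and its extension by Lunøe-Nielsen and Rognes [19], the homotopy limit of $D_kZ$ as $k\to-\infty$ is the 2–completion of $\Sigma^{-1}Z$, for $Z$ bounded below and of finite type. Theorem 2.1 can be regarded as a finite-stage version of that result, uniform in $Z$. The congruence condition keeps the bottom homotopy groups of $Z$ away from the degree in which they would survive to the limit, and from its periodic translates. Lemma 2.2 is what allows us to discard those groups when the congruence condition fails for $M$ itself.

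(2) Cohen's theorem is used only for the lower bound in corollary 1.1. The Embedding Theorem and corollary 1.2 are independent of it.

(3) The bound $t^2\log t$ arises because there are about $t$ layers in step 3, and each costs about $t\log t$ dimensions. A version of the Embedding Theorem with $d$ close to $2t$, in the range of (A), would give Hirsch's conjecture. A version with $d=t+1$ would give the embedding conjecture in that range. We do not know whether any linear bound holds.

## References

[1] **J F Adams**, *A periodicity theorem in homological algebra*, Proc. Cambridge Philos. Soc. 62 (1966) 365–377

[2] **J F Adams, J H Gunawardena, H Miller**, *The Segal conjecture for elementary abelian $p$–groups*, Topology 24 (1985) 435–460

[3] **R L W Brown**, *Immersions and embeddings up to cobordism*, Canad. J. Math. 23 (1971) 1102–1115

[4] **R R Bruner, J P May, J E McClure, M Steinberger**, *$H_\infty$ ring spectra and their applications*, Lecture Notes in Math. 1176, Springer (1986)

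[5] **R L Cohen**, *The immersion conjecture for differentiable manifolds*, Annals of Math. 122 (1985) 237–328

[6] **M C Crabb**, *$\mathbb Z/2$–homotopy theory*, London Math. Soc. Lecture Note Series 44 (1980)

[7] **R De Sapio**, *Embedding $\pi$–manifolds*, Annals of Math. 82 (1965) 213–224

[8] **S Gitler**, *Immersion and embedding of manifolds*, Proc. Sympos. Pure Math. 22 (1971) 87–96

[9] **A Haefliger**, *Plongements différentiables de variétés dans variétés*, Comment. Math. Helv. 36 (1961) 47–82

[10] **A Haefliger**, *Plongements différentiables dans le domaine stable*, Comment. Math. Helv. 37 (1962/63) 155–176

[11] **A Haefliger, M W Hirsch**, *Immersions in the stable range*, Annals of Math. 75 (1962) 231–241

[12] **A Haefliger, M W Hirsch**, *On the existence and classification of differentiable embeddings*, Topology 2 (1963) 129–135

[13] **M W Hirsch**, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959) 242–276

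[14] **P Hu, I Kriz**, *Real-oriented homotopy theory and an analogue of the Adams–Novikov spectral sequence*, Topology 40 (2001) 317–399

[15] **J R Klein**, *Embedding, compression, and the relative Hopf invariant*, arXiv:2602.19266

[16] **U Koschorke, B Sanderson**, *Self-intersections and higher Hopf invariants*, Topology 17 (1978) 283–290

[17] **L G Lewis, J P May, M Steinberger**, *Equivariant stable homotopy theory*, Lecture Notes in Math. 1213, Springer (1986)

[18] **W H Lin**, *On conjectures of Mahowald, Segal and Sullivan*, Math. Proc. Cambridge Philos. Soc. 87 (1980) 449–458

[19] **S Lunøe-Nielsen, J Rognes**, *The topological Singer construction*, Doc. Math. 17 (2012) 861–909

[20] **M Mahowald, F P Peterson**, *Secondary cohomology operations on the Thom class*, Topology 2 (1963) 367–377

[21] **J Milnor**, *The Steenrod algebra and its dual*, Annals of Math. 67 (1958) 150–171

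[22] **E Rees**, *Problems concerning embeddings of manifolds*, Adv. in Math. (China) 19 (1990) 72–79

[23] **C Rourke, B Sanderson**, *The compression theorem III: applications*, Algebr. Geom. Topol. 3 (2003) 857–872

[24] **H Whitney**, *The self-intersections of a smooth $n$–manifold in $2n$–space*, Annals of Math. 45 (1944) 220–246
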